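\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\C}{\mathcal C}
\newcommand{\J}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Stable non-local minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

This paper concerns the regularity of sets in $\R^n$ which are critical for the fractional perimeter of order $s\in(0,1)$ but need not minimize it. We determine when stability can replace minimality in the partial regularity theorem.

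Caffarelli, Roquejoffre and Savin \cite{CRS} proved that the boundary of a minimizer is $C^{1,\alpha}$ away from a closed set of dimension at most $n-2$. The regular part is in fact smooth \cite{BFV}. The bound was lowered to $n-3$ in \cite{SV}, and to $n-8$ for $s$ near $1$ in \cite{CV}. The best bound valid for every $s$ is $n-4$. It comes from the classification of smooth stable cones in $\R^3$, due to Tsiamis \cite{Ts} for small $s$ and to Thompson \cite{Th} in general.

For the area functional, minimality is not needed. By the work of Schoen and Simon \cite{SS} and of Wickramasekera \cite{Wi}, a stationary hypersurface with stable regular part is as smooth as a minimizer, provided its singular set is $\cH^{n-2}$-null. Two crossing hyperplanes show that the proviso is necessary.

Our main result is the non-local version of this theorem, together with a threshold which has no classical counterpart. Let $E$ be stationary, with stable regular part. There is an explicit number $s_*\approx0.917$ with the following properties.
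\begin{itemize}
\item If $s<s_*$, the singular set has dimension at most $n-4$, with no further hypothesis.
\item For every $s$, the same holds unless the singular set contains a topological $(n-2)$-disc. For $s$ near $1$ the bound improves to the optimal $n-8$.
\item For every $s\ge s_*$, such discs do occur.
\end{itemize}

The closest earlier results are these. Millot, Sire and Wang \cite{MSW} developed the compactness theory of stationary sets. An improvement of flatness for such sets is the subject of the preprint \cite{IF}. We therefore claim no novelty for Corollary \ref{epsreg}(a), and include a proof for completeness. Regularity under a stronger notion of stability, or for limits of Allen--Cahn solutions, is studied in \cite{CSV,CFS}. Caselli \cite{Ca} proved that planar cones which are stable away from the vertex are flat for small $s$, in contrast with the cross for $s$ near $1$.

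We do not lower the bound $n-4$ for minimizers themselves. That would require excluding smooth stable cones in $\R^4$, and one would like to exclude them up to $\R^6$ for every $s$. Our theorem is stated in terms of the first dimension in which such cones exist, and it is sharp whatever that dimension is.

The proof is organized as follows:

a) stationary sets are viscosity solutions;

b) singular stable cones exist in the plane exactly when $s\ge s_*$;

c) a stable set close to a union of half-hyperplanes is singular all along their common edge;

d) one singularity of this type produces a disc of singularities;

e) dimension reduction.

\section{\bf Definitions, notations and main result}

Let $n\ge2$, $0<s<1$ and $K(z)=|z|^{-n-s}$. As in \cite{CRS}, $\C E$ is the complement of $E$, and
$$L(A,B)=\iint_{A\times B}K(x-y),\qquad
\J_\Omega(E)=L(E\cap\Omega,\C E)+L(E\setminus\Omega,\C E\cap\Omega).$$
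Sets are identified up to measure zero. A point belongs to $\p E$ if every ball around it meets both $E$ and $\C E$ in positive measure.

Assume $\J_{\Omega'}(E)<\infty$ for all $\Omega'\Subset\Omega$. For $X\in C_c^\infty(\Omega';\R^n)$, let $\delta^jE[X]$ be the $j$-th derivative at $t=0$ of $\J_{\Omega'}((I+tX)E)$. A change of variables gives
\begin{equation}\label{first}
\delta E[X]=\iint_{E\times\C E}\Big[\dv_x\big(K(x-y)X(x)\big)+\dv_y\big(K(x-y)X(y)\big)\Big].
\end{equation}
Likewise $\delta^2E[X]$ is the integral over $E\times\C E$ of a quadratic form in $DX(x)$, $DX(y)$ and $(X(x)-X(y))/|x-y|$, with coefficients bounded by $CK$. Thus, for $j=1,2$,
\begin{equation}\label{bound}
|\delta^jE[X]|\le C\iint_{E\times\C E}K\,\mathcal N_X^{\,j},\qquad
\mathcal N_X=|DX(x)|+|DX(y)|+\frac{|X(x)-X(y)|}{|x-y|}.
\end{equation}

\begin{defn}
A point of $\p E\cap\Omega$ is \emph{regular} if near it $\p E$ is a smooth hypersurface with $E$ on one side. The remaining points form the relatively closed \emph{singular set} $\Sigma_E$.

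The set $E$ is \emph{stationary} in $\Omega$ if $\delta E[X]=0$ for all $X\in C_c^\infty(\Omega;\R^n)$. It is \emph{stable} in $\Omega$ if, in addition, $\delta^2E[X]\ge0$ whenever $X$ is supported in $\Omega\setminus\Sigma_E$.
\end{defn}

Nothing is assumed about the size of $\Sigma_E$. Minimizers are stable.

At its regular points a stationary set satisfies
\begin{equation}\label{EL}
H_E(x):=\mathrm{p.v.}\int(\chi_E-\chi_{\C E})(y)\,K(x-y)\,dy=0.
\end{equation}
Let $U\Subset\Omega\setminus\Sigma_E$ be open, let $M=\p E\cap U$, and let $\nu$ be the outer normal. For $X$ supported in $U$ and $\phi=X\cdot\nu$,
\begin{equation}\label{second}
\delta^2E[X]=Q(\phi):=\iint_{M\times M}(\phi(x)-\phi(y))^2K(x-y)-\int_Mq\,\phi^2,
\end{equation}
where $q$ is continuous and independent of $X$; see \cite[Appendix B]{DPW} and \cite[Theorem 6.1]{F5}. If $E$ is rough elsewhere, apply the formula to a smooth set that agrees with $E$ near $\overline U$. The two energies differ by a volume term with smooth density, which affects only $q$.

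If $E=C_0\times\R^k$, with $C_0$ a cone smooth away from its vertex, one may take for $M$ the whole regular part. Then
\begin{equation}\label{q}
q(x)=\int_M|\nu(x)-\nu(y)|^2K(x-y)\,d\cH^{n-1}(y).
\end{equation}
By approximation, stability gives $Q(\phi)\ge0$ for all Lipschitz $\phi$ with compact support in $M$.

\begin{defn}
Let $n_s$ be the least $m\ge3$ such that $\R^m$ contains a stable cone whose only singular point is its vertex.
\end{defn}

For $m\ge3$ such a cone is also stable under variations that move the vertex. Indeed, by \eqref{bound}, cutting off $X$ in $B_r$ changes $\delta^2$ by a quantity that vanishes with $r^{m-2-s}$. Hence $n_s\ge4$ for every $s$ \cite[Theorem 1.1]{Th}. Moreover $n_s\le8$ for every $s$ \cite{PW}, and $n_s=8$ for $s$ near $1$ \cite[Theorem 1.1]{DSTV}.

With $B$ the Beta function, put
$$h(s)=\int_0^1\frac{(1-t^{s/2})^2}{(1-t)^{2+s}}\,dt,\qquad
g(s)=B\Big(\frac{2+s}4,\frac{2+s}4\Big)+B\Big(1+\frac s2,1+\frac s2\Big)+\frac1{1+s}.$$
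On $(0,1)$ the function $h$ increases from $0$ to $\infty$, while $g$ is positive and decreasing. So there is a unique $s_*$ with
$$h(s_*)=g(s_*).$$
Numerically $s_*\approx0.917$. This value is not used in the proofs.

\begin{thm}\label{main}{\bf Main theorem}

Let $E$ be stable in $\Omega\subset\R^n$. Then $\Sigma_E=\Sigma'\cup\Sigma''$, where:

a) $\Sigma''$ has Hausdorff dimension at most $n-n_s\le n-4$, and is empty if $n<n_s$;

b) every neighborhood of a point of $\Sigma'$ contains a topological $(n-2)$-disc made of singular points;

c) $\Sigma'$ is empty if $s<s_*$.

In particular, if either $s<s_*$ or $\cH^{n-2}(\Sigma_E)=0$, then $\p E\cap\Omega$ is smooth outside a closed set of dimension at most $n-n_s$.
\end{thm}

Minimizers satisfy $\cH^{n-2}(\Sigma_E)=0$ by \cite{SV}. So the theorem contains the bounds $n-4$ and $n-8$ quoted above. Neither of its two thresholds can be improved.

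\begin{prop}\label{sharp}
If $s\ge s_*$, the set $\{x_1x_2>0\}$ is stable in $\R^n$. For every $s$ and every $n\ge n_s$, there is a stable set in $\R^n$ whose singular set is a plane of dimension $n-n_s$.
\end{prop}

\section{\bf Compactness and tangent cones}

Let $\tilde u(x,z)$ be the extension of $\chi_E-\chi_{\C E}$ to $\R^{n+1}_+$, as in \cite[Section 7]{CRS}, and let
$$\Phi_E(x,r)=r^{s-n}\int_{B_r^+(x)}z^{1-s}|\nabla\tilde u|^2.$$
We use the following facts from \cite[Section 6]{MSW}.

\begin{thm}\label{msw}
a) If $E$ is stationary in $\Omega$, then $\Phi_E(x,r)$ is nondecreasing in $r$ for $r<\mathrm{dist}(x,\p\Omega)$. If $\Omega=\R^n$ and it is constant, then $E$ is a cone with vertex $x$.

b) Let $E_k$ be stationary in $B_{R_k}$, where $R_k\to\infty$, and assume $\limsup_k\Phi_{E_k}(0,R)<\infty$ for each $R$. Then a subsequence converges in $L^1_{loc}$ to a set $E$ which is stationary in $\R^n$. Along it, $\p E_k\to\p E$ locally in the Hausdorff sense, and $\Phi_{E_k}(x_k,r)\to\Phi_E(x,r)$ whenever $x_k\to x$.
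\end{thm}

We write $E_k\to E$ for convergence as in b). By \cite[Proposition 7.1]{CRS},
\begin{equation}\label{growth}
\J_{B_r(x)}(E)\le C\big(1+\Phi_E(x,2r)\big)r^{n-s}.
\end{equation}
Part b) applies to $(E-x_k)/r_k$ whenever $r_k\to0$ and $x_k$ stays in a compact subset of $\Omega$. It follows that, for $x\in\p E$ in such a compact set and $r$ small,
\begin{equation}\label{density}
|E\cap B_r(x)|\ge cr^n,\qquad|\C E\cap B_r(x)|\ge cr^n.
\end{equation}
Otherwise some limit would have $0$ on its boundary while one of its phases is null in $B_1$.

The density $\Theta_E(x)=\lim_{r\to0}\Phi_E(x,r)$ is upper semicontinuous. The limits of $(E-x)/r_k$ are stationary cones, the \emph{tangent cones} at $x$. If a cone is invariant under translations along a subspace $V$, its tangent cones at a point $y\notin V$ are invariant along $V+\R y$.

Theorem \ref{msw} also yields Almgren's stratification (see \cite{Wh,MSW}):
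\begin{equation}\label{strata}
\begin{minipage}{0.82\textwidth}
the points of $\p E$ at which no tangent cone is invariant along a subspace of dimension $k+1$ form a set of dimension at most $k$.
\end{minipage}
\end{equation}

\section{\bf The Euler-Lagrange equation for stationary sets}

The next theorem extends \cite[Theorem 5.1]{CRS} to stationary sets. As in the maximum principle of Solomon and White \cite{SW}, we push the surface away from a barrier. A triangle inequality gives the short-range interactions the right sign.

\begin{thm}\label{visc}
Let $E$ be stationary in $\Omega$, and assume $E$ contains a ball tangent to $\p E$ at $p\in\Omega$. Then $H_E(p)\le0$.
\end{thm}

\begin{proof}
Because of the tangent ball, $H_E(p)$ exists in $(-\infty,\infty]$. After shrinking the ball and changing coordinates, we may assume
$$B_1\subset E,\qquad \overline B_2\subset\Omega,\qquad \p E\cap\p B_1=\{p\}.$$
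The sets $\C E\cap B_{e^\eps}$ then shrink to $p$ as $\eps\to0$. Let $V(\eps)$ be their measure. By \eqref{density}, $V(\eps)\ge c\eps^n$. So we can let $\eps\to0$ along a sequence for which
\begin{equation}\label{doubling}
V(2\eps)\le4^{n+1}V(\eps/2).
\end{equation}
Take $\beta\in C_c^\infty(-\eps,\eps)$ with $0\le\beta\le1$ and $\beta=1$ on $[0,\eps/2]$. Set
$$\Psi(a)=\int_a^\infty\beta(t)\,dt,\qquad X(x)=\Psi(\log|x|)\,x.$$

With $\sigma=(n+s)/2$ and $D=|x-y|^2/(|x||y|)$, we have
$$K(x-y)=\frac{(|x||y|)^{-\sigma}}{\Gamma(\sigma)}\int_0^\infty\lambda^{\sigma-1}e^{-\lambda D}\,d\lambda.$$
Fix $\rho\in(0,1)$ and split the integral at $\lambda=\rho^{-2}$. Call $K_1$ the part with $\lambda<\rho^{-2}$ and $K_2$ the rest. Then \eqref{first} splits as $0=I_1+I_2$.

Since $X$ is Lipschitz and $X(0)=0$, the derivative of $D$ along $(X(x),X(y))$ is at most a constant times $D$. Hence $I_1$ and $I_2$ converge absolutely, and the $\lambda$-integral may be taken last.

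\smallskip
{\it Step 1: the long-range part.} The kernel $K_1$ is not singular on the diagonal. For $y\in\C E$ we have $\int_{\R^n}\dv_x(K_1X)\,dx=0$. Therefore
$$I_1=\int_{\C E}\dv(f_\rho X)\,dx,\qquad f_\rho(x)=\int K_1(x,y)(\chi_E-\chi_{\C E})(y)\,dy.$$
The function $f_\rho$ is $C^1$ near $p$. Also $\dv X=n\Psi-\beta$ and $0\le\Psi\le2\eps$. So if $f_\rho(p)\ge0$, then as $\eps\to0$
\begin{equation}\label{I1}
I_1\le-f_\rho(p)V(\eps/2)+o(1)V(\eps).
\end{equation}

We claim that $f_\rho(p)\to H_E(p)$ as $\rho\to0$. Write $K_1=K\zeta(D/\rho^2)$, where $\zeta$ increases from $0$ to $1$ and $\tau\zeta'(\tau)$ is bounded. Let $\Pi\supset B_1$ be the half-space tangent at $p$.

The negative part of $\chi_E-\chi_\Pi$ is integrable against $K(p-\cdot)$. By monotone convergence, $2\int K_1(p,y)(\chi_E-\chi_\Pi)\,dy\to H_E(p)$. By symmetry, what remains of $f_\rho(p)$ equals
$$\int K(p-y)\Big[\zeta\Big(\frac{|p-y|^2}{\rho^2|y|}\Big)-\zeta\Big(\frac{|p-y|^2}{\rho^2}\Big)\Big](\chi_\Pi-\chi_{\C\Pi})\,dy.$$
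The bracket is bounded by $C\min\{1,|p-y|\}$ and tends to $0$ pointwise. Since $s<1$, dominated convergence proves the claim.

\smallskip
{\it Step 2: the short-range part.} Write $x=e^a\omega$ and $y=e^b\omega'$ with $|\omega|=|\omega'|=1$. Then $D=2\cosh(a-b)-2+|\omega-\omega'|^2$. Put $\kappa=(n-s)/2$ and
$$\cK(a,b)=e^{\kappa(a+b)-\lambda(2\cosh(a-b)-2)},$$
$$\Delta(a,b)=\iint|\chi_E(e^a\omega)-\chi_E(e^b\omega')|\,e^{-\lambda|\omega-\omega'|^2}\,d\omega\,d\omega'.$$
With this notation $I_2=\Gamma(\sigma)^{-1}\int_{\rho^{-2}}^\infty\lambda^{\sigma-1}I(\lambda)\,d\lambda$, where
$$I(\lambda)=\iint_{a<b}\Delta(a,b)\big[\p_a(\Psi(a)\cK)+\p_b(\Psi(b)\cK)\big]\,da\,db.$$
Since $\p_a\cK+\p_b\cK=2\kappa\cK$, we get $I(\lambda)=\int\beta(t)T(t)\,dt$ with
$$T(t)=-\int_\R\cK(t,b)\Delta(t,b)\,db+\iint_{a<t<b}\p_a\cK\,\Delta+2\kappa\iint_{a<b<t}\cK\Delta.$$

The function $\Delta$ satisfies
\begin{equation}\label{triangle}
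\Delta(a,b)\le\Delta(a,t)+\Delta(t,b).
\end{equation}
Indeed,
$$e^{-\lambda|\omega-\omega'|^2}=c_\lambda\int_{\R^n}e^{-2\lambda|\omega-\xi|^2}e^{-2\lambda|\omega'-\xi|^2}\,d\xi.$$
So $e^{-\lambda|\omega-\omega'|^2}d\omega\,d\omega'$ is a positive superposition of products $\mu\otimes\mu$ of probability measures. For each such product, \eqref{triangle} follows by inserting $\chi_E(e^t\omega'')$ and integrating $\omega''$ against $\mu$.

For $a<b$ we have $\p_a\cK>0$. Moreover
$$\int_{-\infty}^t\p_a\cK\,da=\cK(t,b),\qquad\int_t^\infty\p_a\cK\,db=\cK(a,t)+2\kappa\int_t^\infty\cK(a,b)\,db.$$
When \eqref{triangle} is used in the second term of $T$, the first term cancels. We are left with
\begin{equation}\label{T}
T(t)\le2\kappa\iint_{a<t<b}\cK(a,b)\Delta(a,t)+2\kappa\iint_{a<b<t}\cK\Delta.
\end{equation}

Let $A(t)$ be the measure of $\{\omega:e^t\omega\in\C E\}$. Then
$$\Delta(a,t)\le C\lambda^{-(n-1)/2}(A(a)+A(t)),\qquad\int_{-\infty}^\eps A\le V(\eps).$$
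For $a<\eps$ and $b=a+\tau$ we have $\cK\le Ce^{\kappa\tau-\lambda\tau^2}$, and $\int_0^\infty\tau e^{\kappa\tau-\lambda\tau^2}d\tau\le C/\lambda$. So the first term in \eqref{T} contributes at most $C\lambda^{-(n+1)/2}V(\eps)$ to $I(\lambda)$. It therefore contributes at most $C\rho^{1-s}V(\eps)$ to $I_2$.

The second term contributes at most $C\eps L(E,\C E\cap B_{e^\eps})$ to $I_2$. To estimate it, take a maximal $\eps$-separated family $x_i$ in $\p E\cap\overline B_{e^\eps}$. Since $B_1\subset E$, the balls $B_{3\eps}(x_i)$ cover $\C E\cap B_{e^\eps}$. By \eqref{density} there are at most $C\eps^{-n}V(2\eps)$ of them. By \eqref{growth}, $L(E,\C E\cap B_{e^\eps})\le C\eps^{-s}V(2\eps)$. Altogether
\begin{equation}\label{I2}
I_2\le C(\rho^{1-s}+\eps^{1-s})V(2\eps),
\end{equation}
with $C$ independent of $\rho$ and $\eps$.

\smallskip
{\it Step 3.} Combine $I_1+I_2=0$ with \eqref{doubling}, \eqref{I1} and \eqref{I2}, and let $\eps\to0$. This gives $f_\rho(p)\le C\rho^{1-s}$. Now let $\rho\to0$.
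\end{proof}

\begin{cor}\label{epsreg}
a) If a stationary set has a half-space as a tangent cone at $x$, then $x$ is regular.

b) If $E_k\to E$ and $x$ is a regular point of $E$, then near $x$ the boundaries $\p E_k$ are smooth graphs for large $k$, and they converge in $C^1$.

c) If $E_k\to E$ and each $E_k$ is stable, then $E$ is stable.
\end{cor}

\begin{proof}
By \cite[Theorem 6.1]{CRS}, if $\p E\cap B_1$ lies in a sufficiently thin strip, with the two phases on opposite sides, then $\p E\cap B_{1/2}$ is a $C^{1,\gamma}$ graph with universal bounds. Here $\gamma$ is any fixed number less than $s$. The proof uses minimality only through the conclusion of Theorem \ref{visc}, for $E$ and for $\C E$. The bootstrap to smoothness in \cite{BFV} uses only the equation. Both results therefore hold for stationary sets. With the Hausdorff convergence in Theorem \ref{msw}, this gives a) and b).

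For c), let $X$ be supported away from $\Sigma_E$. By b), it is supported away from $\Sigma_{E_k}$ for large $k$. Also by b), the pairs with $|x-y|<r$ contribute at most $Cr^{1-s}$ to $\delta^2E_k[X]$, uniformly in $k$. On the remaining pairs we use the $L^1_{loc}$ convergence. Thus $\delta^2E_k[X]\to\delta^2E[X]$.
\end{proof}

\section{\bf Cones in the plane}

\begin{lem}\label{cyl}
Let $m\ge2$ and let $C_0\subset\R^m$ be a cone which is smooth away from its vertex. Then $C=C_0\times\R^k$ is stable if and only if $C_0$ is stable.
\end{lem}

\begin{proof}
Integrating $K$ over $\R^k$ gives a constant $c$ times the kernel of $\R^m$. So \eqref{EL} holds on the regular part of $C$ if and only if it holds on that of $C_0$. For both sets this is equivalent to stationarity. Indeed, by \eqref{bound}, cutting off $X$ within distance $r$ of $\{0\}\times\R^k$ changes the first variation by $O(r^{m-1-s})$.

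Given $\phi$ on the regular part of $\p C$, let $\bar\phi(x)=\|\phi(x,\cdot)\|_{L^2(\R^k)}$. Then
$$\int(\phi(x,y)-\phi(x',y+w))^2dy\ge(\bar\phi(x)-\bar\phi(x'))^2,$$
and so $Q_C(\phi)\ge c\,Q_{C_0}(\bar\phi)$.

Conversely, take $\phi=R^{-k/2}\phi_0(x)\chi(y/R)$ with $\int\chi^2=1$. The integral above equals $(\phi_0(x)-\phi_0(x'))^2$, up to an error bounded by $C|\phi_0(x)\phi_0(x')|\min\{1,|w|^2/R^2\}$. By dominated convergence, $Q_C(\phi)\to c\,Q_{C_0}(\phi_0)$ as $R\to\infty$.
\end{proof}

\begin{defn}
A \emph{junction cone} is a stationary cone which is singular at $0$ and is invariant along an $(n-2)$-dimensional subspace, called its \emph{edge}. A \emph{junction point} of $E$ is a point at which some tangent cone is a junction cone.
\end{defn}

At a boundary point off the edge, the tangent cones of a junction cone are invariant in $n-1$ directions. They are therefore half-spaces, and the point is regular. So a junction cone has the form $C_0\times\R^{n-2}$, where $C_0$ is bounded by an even number $2j$ of rays.

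\begin{lem}\label{rays}
We have $j\ge2$. If $j=2$, then $C_0$ is a rotation of $\{x_1x_2>0\}$.
\end{lem}

\begin{proof}
For $0<\theta<2\pi$ let
$$w(\theta)=\int_0^\infty\frac{t\,dt}{(1+t^2-2t\cos\theta)^{1+s/2}},\qquad W(\theta)=\int_\theta^\pi w.$$
The function $w$ is positive, symmetric about $\pi$, and strictly decreasing on $(0,\pi]$. Suppose the other rays make angles $\theta_1<\dots<\theta_{2j-1}$ with a given ray. Then \eqref{EL} on that ray reads $\sum_l(-1)^lW(\theta_l)=0$. If $j=1$, this forces $\theta_1=\pi$, and $C_0$ is not singular.

Let $j=2$, and let $\alpha_1,\dots,\alpha_4$ be the consecutive angles. We may assume $\eps:=\pi-\alpha_1-\alpha_2\ge0$. The equations on the ray between $\alpha_4$ and $\alpha_1$, and on the ray between $\alpha_2$ and $\alpha_3$, are
$$\int_{\alpha_1}^{\alpha_4}w=\int_{\pi-\eps}^\pi w=\int_{\alpha_2}^{\alpha_3}w.$$
Since $(\alpha_4-\alpha_1)+(\alpha_3-\alpha_2)=2\eps$, one of the two outer integrals is over an interval of length at least $\eps$. That interval starts to the left of $\pi-\eps$. If $\eps>0$, this contradicts the monotonicity of $w$.

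So $\eps=0$, which gives $\alpha_1=\alpha_4$ and $\alpha_2=\alpha_3$. The other two rays give $\alpha_1=\alpha_2$ in the same way.
\end{proof}

\begin{thm}\label{planar}{\bf The threshold}

There is a stable junction cone if and only if $s\ge s_*$. In that case $\{x_1x_2>0\}$ is one.
\end{thm}

\begin{proof}
By Lemma \ref{cyl} we may take $n=2$. We separate the radial variable, as in \cite{Ca,Ts,Th}. Let
$$P_\theta(\tau)=(2\cosh\tau-2\cos\theta)^{-1-s/2},\qquad
k_0(\theta)=\int_\R P_\theta,\qquad k(\theta)=\int_\R\cosh\frac{s\tau}2\,P_\theta.$$
The substitution $t=e^\tau$ gives
$$k(\theta)=\int_0^\infty\frac{dt}{(1+t^2-2t\cos\theta)^{1+s/2}},\qquad
\int_\R\Big(\cosh\frac{s\tau}2-1\Big)P_0=h(s),$$
and also
\begin{equation}\label{g}
2k_0(\pi/2)+k_0(\pi)+k(\pi)=g(s).
\end{equation}

Number the rays cyclically, and let $\theta_{il}\in[0,2\pi)$ be the angle from ray $i$ to ray $l$. The scalar product of their outer normals is $(-1)^{i-l}\cos\theta_{il}$. On ray $i$ write $\phi=r^{s/2}\psi_i(\log r)$.

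Take points at radii $e^a$ and $e^b$ on rays $i$ and $l$. In the variables $a,b$, the integrand of the double integral in \eqref{second} is $P_{\theta_{il}}(a-b)$ times
$$(\psi_i(a)-\psi_l(b))^2+(e^{s(a-b)/2}-1)\psi_i(a)^2+(e^{s(b-a)/2}-1)\psi_l(b)^2.$$
Integrate over $|a-b|>\eps$, let $\eps\to0$, and use \eqref{q}. We obtain
\begin{equation}\label{gs}
Q(\phi)=\sum_{i,l}\iint P_{\theta_{il}}(a-b)(\psi_i(a)-\psi_l(b))^2+2\sum_i\big(h(s)-G_i\big)\int\psi_i^2,
\end{equation}
where
$$G_i=\sum_{l\ne i}\Big[k_0(\theta_{il})-(-1)^{i-l}k(\theta_{il})\cos\theta_{il}\Big].$$

For the cross, $G_i=g(s)$ by \eqref{g}. The cross satisfies \eqref{EL} by symmetry, so it is stable when $s\ge s_*$.

Conversely, assume $C_0$ is stable, and take $\psi_i(a)=\chi(a/R)$ for all $i$. The first sum in \eqref{gs} is $O(1/R)$, while the second is proportional to $R$. Hence the mean $\bar G$ of the $G_i$ is at most $h(s)$. By Lemma \ref{rays}, it remains to show that $\bar G\ge g(s)$ when $j\ge3$.

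\smallskip
{\it The terms with $k$.} The function $F(\theta)=k(\theta)\cos\theta$ is increasing in $c=\cos\theta$, because
$$\frac{dF}{dc}=\int_0^\infty\frac{1+t^2+stc}{(1+t^2-2tc)^{2+s/2}}\,dt>0.$$
So $F-F(\pi)$ is nonnegative, decreases on $(0,\pi]$ and increases on $[\pi,2\pi)$. In the alternating sum $\sum_{l=1}^{2j-1}(-1)^{l+1}F(\theta_{i,i+l})$, the first and the last sign are positive. Group the terms in pairs, starting from each end and stopping at $\pi$. This shows that the sum is at least $F(\pi)=-k(\pi)$.

\smallskip
{\it The terms with $k_0$.} Put $r=2\sin(\theta/2)$ and substitute $2\sinh(\tau/2)=ry$. Then
\begin{equation}\label{k0}
k_0(\theta)=\int_\R r^{-1-s}\Big(1+\frac{r^2y^2}4\Big)^{-1/2}\frac{dy}{(1+y^2)^{1+s/2}}.
\end{equation}
For $b\ge0$, the function $r^{-1-s}(1+br^2)^{-1/2}$ is decreasing. It is also log-convex, since the second derivative of its logarithm is at least $(1+s-\frac14)r^{-2}$. As $r$ is concave in $\theta$, it follows that $k_0$ is convex on $(0,2\pi)$ and decreasing on $(0,\pi]$.

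For fixed $l$, the angles $\theta_{i,i+l}$ have mean $\pi l/j$. Jensen's inequality and $j\ge3$ give
\begin{align*}
\bar G&\ge\sum_{l=1}^{2j-1}k_0(\pi l/j)-k(\pi)\ge2k_0(\pi/3)+2k_0(2\pi/3)+k_0(\pi)-k(\pi)\\
&\ge4k_0(\pi/2)+k_0(\pi)-k(\pi).
\end{align*}
By \eqref{k0} and Jensen's inequality again,
$$k_0(\pi/2)\ge\sqrt2\,k_0(\pi)=\sqrt2\int_0^1(t(1-t))^{s/2}dt\ge\sqrt2\,e^{-s}\ge\frac1{1+s}=k(\pi).$$
With \eqref{g}, this yields $\bar G\ge g(s)$.
\end{proof}

\section{\bf Junction points}

The estimate below adapts an argument of Cinti, Serra and Valdinoci \cite{CSV} to sets with singularities. We write $\nu_e^\pm$ for the positive and negative parts of $\nu\cdot e$.

\begin{lem}\label{est}
Let $E$ be stable in $B_5$, with no junction points there. Assume $\J_{B_r(x)}(E)\le\Lambda r^{n-s}$ for $x\in\overline B_2$ and $r\le2$. Let $M$ be the regular part of $\p E\cap B_1$. Then, for every unit vector $e$,
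$$\iint_{M\times M}\nu_e^+(x)\,\nu_e^-(y)\,K(x-y)\le C(n,s)\Lambda.$$
\end{lem}

\begin{proof}
By Corollary \ref{epsreg}(a), no tangent cone at a singular point is invariant in $n-2$ directions. So $\Sigma_E$ is empty if $n=2$. If $n\ge3$, then \eqref{strata} gives $\dim\Sigma_E\le n-3<n-2-s$.

Given $\rho\in(0,1)$, we can therefore cover $\Sigma_E\cap\overline B_2$ by finitely many balls $B_{r_i}(x_i)$, $i\ge1$, centered on it, with $r_i<\rho$ and $\sum r_i^{n-2-s}\le1$. Choose cutoff functions with values in $[0,1]$ as follows:
\begin{itemize}
\item $\eta_i=0$ in $B_{r_i}(x_i)$, $\eta_i=1$ outside $B_{2r_i}(x_i)$, and $|\nabla\eta_i|\le C/r_i$;
\item $\eta_0\in C_c^\infty(B_2)$ and $\eta_0=1$ in $B_1$.
\end{itemize}
The function $\eta=\min_{i\ge0}\eta_i$ is Lipschitz and is supported away from $\Sigma_E$.

Let $\phi=\eta\,\nu\cdot e$. By stability and \eqref{second},
$$0\le Q(|\phi|)=Q(\phi)-8\iint\phi^+(x)\phi^-(y)K(x-y).$$
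Apply \eqref{bound} to mollifications of $\eta e$ and pass to the limit. This gives
$$Q(\phi)\le C\iint_{E\times\C E}K\,\mathcal N_{\eta e}^2\le C\sum_{i\ge0}\iint_{E\times\C E}K\,\mathcal N_{\eta_ie}^2.$$
For $i\ge1$ we have $\mathcal N_{\eta_ie}\le C/r_i$, and it vanishes unless $x$ or $y$ lies in $B_{2r_i}(x_i)$. Thus
$$Q(\phi)\le C\Lambda\Big(1+\sum r_i^{n-2-s}\Big)\le C\Lambda.$$
As $\rho\to0$ we have $\eta\to1$ pointwise on $M$, and Fatou's lemma finishes the proof.
\end{proof}

The next statement corresponds to the absence of gaps in the work of Simon \cite{Si} and Wickramasekera \cite{Wi}.

\begin{prop}\label{gaps}
Let $E_k$ be stable and $E_k\to C$, where $C$ is a junction cone with edge $V$. Then every point of $V$ is a limit of junction points of $E_k$. Every limit of singular points of $E_k$ lies in $V$.
\end{prop}

\begin{proof}
The second assertion follows from Corollary \ref{epsreg}(b).

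Suppose the first one fails. After translating along $V$, dilating and passing to a subsequence, the sets $E_k$ have no junction points in $B_5$. By \eqref{growth}, Lemma \ref{est} applies with $\Lambda$ independent of $k$. By Corollary \ref{epsreg}(b) and Fatou's lemma, its conclusion holds for $C$ as well.

The boundary of $C$ has at least four faces. So two adjacent faces have different normals $\nu_1\ne\nu_2$. Take $e$ in the direction of $\nu_1-\nu_2$. Then $\nu_1\cdot e>0>\nu_2\cdot e$. These two faces contribute to the integral at least
$$c\int_0^{1/4}\!\!\int_0^{1/4}\frac{dr\,dr'}{(r+r')^{2+s}}=\infty,$$
which is a contradiction.
\end{proof}

\begin{cor}\label{closed}
If $E_k\to E$, and the sets $E_k$ are stable and have no junction points, then $E$ has no junction points.
\end{cor}

\begin{proof}
Suppose $y$ is a junction point of $E$. By a diagonal argument, along a subsequence there are $r_k\to0$ such that $(E_k-y)/r_k$ converges to a junction cone. This contradicts Proposition \ref{gaps}.
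\end{proof}

\begin{thm}\label{disc}{\bf Discs of singular points}

If $E$ is stable in $\Omega$ and has a junction point in $\Omega$, then $\Sigma_E$ contains a topological $(n-2)$-disc.
\end{thm}

\begin{proof}
For $n=2$ the disc is a point, so let $n\ge3$. Let $\theta$ be the infimum of $\Theta_E$ over the junction points in $\Omega$, and put
$$S=\{x\in\Sigma_E:\ \Theta_E(x)\ge\theta\}.$$
This set is relatively closed and contains all the junction points. Fix $\delta\in(0,1/100)$. For $x\in S$ we use two definitions.
\begin{itemize}
\item $S$ is \emph{flat} at $(x,r)$ if there is an $(n-2)$-plane $V\ni x$ such that $S\cap B_r(x)$ is within $\delta r$ of $V$, and $V\cap B_r(x)$ is within $\delta r$ of $S$.
\item $S$ \emph{spans} at $(x,r)$ if $S\cap\overline B_r(x)$ is not within $r/10$ of any $(n-3)$-plane.
\end{itemize}
By Proposition \ref{gaps},
\begin{equation}\label{flat}
\begin{minipage}{0.82\textwidth}
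if $x_k\in S$ and $(E-x_k)/r_k$ converges to a junction cone, then $S$ is flat at $(x_k,r_k)$ for large $k$.
\end{minipage}
\end{equation}

\smallskip
{\it Step 1: if $S$ is flat at $(x,r)$, then it spans at $(x',r')$ for all $x'\in S\cap B_{r/2}(x)$ and $r/4\le r'\le r/2$.}

Consider the disc in $V$ of radius $r'/2$ centered at the projection of $x'$. It lies in $B_r(x)$, and each of its points is within $\delta r$ of $S\cap B_{r'}(x')$. Given any $(n-3)$-plane, the disc contains a point at distance at least $r'/2$ from it. Since $r'/2-\delta r>r'/10$, the claim follows.

\smallskip
{\it Step 2: there is $\eta>0$ with the following property. Suppose $x\in S$, $B_{2r/\eta}(x)\subset\Omega$, and $\Phi_E(y,r/\eta)\le\theta+\eta$ for all $y\in\overline B_r(x)$. If $S$ spans at $(x,r)$, then it is flat at $(x,r)$.}

Otherwise there are counterexamples $(x_k,r_k)$ with $\eta=1/k$. Along a subsequence, $(E-x_k)/r_k\to C$, and the sets $(S-x_k)/r_k\cap\overline B_1$ converge to a compact set $Z\ni0$. The set $Z$ lies in no $(n-3)$-plane.

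By monotonicity and Theorem \ref{msw}(b), $\Phi_C(y,R)=\theta$ for all $y\in Z$ and all $R>0$. So $C$ is a cone with respect to every point of $Z$. It is therefore invariant along the span of $Z$, which has dimension at least $n-2$. By Corollary \ref{epsreg}(b), the origin is a singular point of $C$. Thus $C$ is a junction cone, and this contradicts \eqref{flat}.

\smallskip
{\it Step 3.} Choose a junction point $x_0$ with $\Theta_E(x_0)<\theta+\eta$. Then choose $\rho$ with $B_{3\rho}(x_0)\subset\Omega$ and $\Phi_E(x_0,\rho)<\theta+\eta$. By continuity, $\Phi_E(y,\rho)<\theta+\eta$ for $y$ in some ball $B_{\rho_1}(x_0)$ with $\rho_1\le\rho$. By \eqref{flat}, $S$ is flat at $(x_0,r_0)$ for some $r_0\le\min\{\eta\rho,\rho_1\}$.

The hypotheses of Step 2 on $\Omega$ and $\Phi_E$ now hold for all $x\in S\cap B_{r_0/2}(x_0)$ and $r\le r_0/2$. Applying Steps 1 and 2 alternately, we find that $S$ is flat at all these $(x,r)$.

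If $\delta$ is small, depending on $n$, Reifenberg's theorem \cite{R} states that a closed set which is flat at all these points and scales is a topological $(n-2)$-disc near $x_0$.
\end{proof}

\section{\bf Dimension reduction}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma'$ be the closure in $\Omega$ of the set of junction points, and let $\Sigma''=\Sigma_E\setminus\Sigma'$.

Part b) is Theorem \ref{disc}, applied in the given neighborhood. Tangent cones are stable by Corollary \ref{epsreg}(c). So part c) follows from Theorem \ref{planar}.

For a), let $\mathcal F$ be the family of stable cones in $\R^n$ which are singular at the origin and have no junction points. By Corollaries \ref{epsreg} and \ref{closed}, every tangent cone at a point of $\Sigma''$ belongs to $\mathcal F$. If $\mathcal F$ is empty, so is $\Sigma''$.

Otherwise choose $C=C_0\times\R^k$ in $\mathcal F$ with $k$ as large as possible. By \eqref{strata}, $\dim\Sigma''\le k$.

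The cone $C_0$ is smooth away from its vertex. Indeed, a tangent cone of $C$ at a singular point outside $\{0\}\times\R^k$ would belong to $\mathcal F$ and be invariant in $k+1$ directions. Since $C$ is not a junction cone, $n-k\ge3$. By Lemma \ref{cyl}, $C_0$ is stable. Hence $n-k\ge n_s$, which proves a).

Finally, a topological $(n-2)$-disc has positive $\cH^{n-2}$ measure \cite[Chapter VII]{HW}. So $\Sigma'$ is also empty when $\cH^{n-2}(\Sigma_E)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
The first assertion is part of Theorem \ref{planar}. For the second, let $C_0\subset\R^{n_s}$ be a cone as in the definition of $n_s$. By Lemma \ref{cyl}, the set $C_0\times\R^{n-n_s}$ is stable.
\end{proof}

\end{document}
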